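\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Counterfeit Hasse--Weil $L$-functions}
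\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that functional equations cannot detect whether a collection of
curves over the completions of $\Q$ has a global origin. For every large
$g$ we choose curves $C_p/\Q_p$ of genus $g$ such that all tensor
constructions of their cohomology, twisted by all Dirichlet characters,
have $L$-functions with the analytic continuation and the exact functional
equation predicted for a curve over $\Q$. The resulting Dirichlet series
has integer coefficients, obeys the Sato--Tate law, and is congruent modulo
any $n$, at all but finitely many primes, to that of a genuine curve.
Nevertheless it is neither motivic nor automorphic, and it violates the
Riemann hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{serre}, Serre wrote down the functional equation that the
$L$-function of a variety over $\Q$ ought to satisfy. Every ingredient of
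his recipe is local, so it applies just as well to the following objects.

\begin{definition}\label{def:adelic}
An \emph{adelic curve} of genus $g$ is a family $\CC=(C_v)_{v\le\infty}$ of
smooth, projective, geometrically connected curves $C_v/\Q_v$ of genus $g$,
almost all having good reduction. The first cohomology of $C_v$, unitarily
normalized, gives a tempered Langlands parameter $\phi_v$ with values in
$\USp(2g)$. For a representation $r$ of $\USp(2g)$ and a primitive
Dirichlet character $\chi$, put $V_v=(r\circ\phi_v)\otimes\chi_v$ and
$$
L(s,\CC,r\otimes\chi)=\prod_pL(s,V_p),\qquad
\Lambda(s,\CC,r\otimes\chi)=N^{s/2}L(s,V_\infty)L(s,\CC,r\otimes\chi),
$$
where $N$ is the product of the local conductors \cite{tate}. We say that
$\CC$ has the \emph{Hasse--Weil property} if, for every non-trivial
irreducible $r$ and every $\chi$, the function $\Lambda$ is entire of finite
order, bounded in vertical strips and non-zero on $\Re(s)=1$, and satisfies
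$$
\Lambda(s)=\epsilon\,\overline{\Lambda(1-\bar s)},
$$
where $\epsilon$ is the product of the local root numbers.
\end{definition}

We write $L(s,\CC)$ when $r$ is the standard representation and $\chi$ is
trivial. The Dirichlet series $L(s-\frac12,\CC)$ has integer coefficients.

A curve over $\Q$ with Sato--Tate group $\USp(2g)$ is expected to have the
Hasse--Weil property. In genus $1$ there is a converse: by Weil's theorem
\cite{weil} and the Eichler--Shimura construction, the property forces
$L(s,\CC)$ to be the $L$-function of an elliptic curve over $\Q$.

The axiomatic theory of $L$-functions rests on the expectation that this is
typical. Selberg's class \cite{selberg} has been conjectured to consist of
automorphic $L$-functions. This is known in degree less than $2$
\cite{cg,kp1,kp7}, also for Booker's more general $L$-data
\cite{booker,oliver}; see \cite{kp22,blz} for work on degree $2$. For higher
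degree, it has been proposed to strengthen the axioms in three ways.
\begin{enumerate}
\item \emph{Twists.} Cogdell and Piatetski-Shapiro \cite[p.~166]{cps}
conjectured that the analytic properties of all character twists imply
automorphy, up to finitely many places.
\item \emph{Tensor products.} Booker \cite[\S1.3]{booker} pointed out that
automorphic $L$-data should form a ring under the Rankin--Selberg product,
and that the classification results make almost no use of this.
\item \emph{Integrality.} Farmer, Pitale, Ryan and Schmidt \cite{fprs} gave
much stricter axioms than Selberg's. They conjectured that the primitive
functions satisfying them are automorphic, and that those with integral
coefficients are motivic.
\end{enumerate}

The third condition differs in kind from the others. Functional equations
can have continuous families of solutions, at least without an Euler product
\cite{kmpsw}, but integrality leaves only finitely many choices at each
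prime. The coefficients can no longer be deformed, and yet they must satisfy
infinitely many transcendental identities exactly. In this paper we show
that all three conditions together are insufficient, even if each Euler
factor is required to come from a curve.

\subsection{Main results}
\begin{theorem}[Counterfeit curves]\label{thm:curves}
Let $g\ge15000$ and $\beta\in(\frac12,1)$, and let $C/\Q$ be the curve
$y^2=(x^{2g}-1)(x-\lambda_0)$ for some $\lambda_0\in\Q\setminus\{\pm1\}$.
For every sufficiently large prime $\ell$ there is a continuum of adelic
curves $\CC$ of genus $g$, with distinct $L$-functions, such that:
\begin{itemize}
\item[(i)] $C_p$ has good reduction for $p\ne\ell$, and $L(s,\CC)$ has
conductor $\ell$;
\item[(ii)] $\CC$ has the Hasse--Weil property;
\item[(iii)] for each $n\ge1$, the Jacobians of $C_p$ and $C$ have isomorphic
$n$-torsion over $\Q_p$ for all but finitely many $p$;
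\item[(iv)] $L(\beta,\CC)=0$, and with this possible exception none of the
functions $L(s,\CC,r\otimes\chi)$, $r$ irreducible, vanishes for
$\Re(s)\ge\frac{249}{250}$;
\item[(v)] even up to finitely many Euler factors, $L(s,\CC)$ is neither the
$L$-function of a motive over $\Q$ nor a product of integer powers of unitary
cuspidal automorphic $L$-functions.
\end{itemize}
\end{theorem}

By the usual Tauberian argument, (ii) implies that the Frobenius classes of
$\CC$ are equidistributed in $\USp(2g)$.

Theorem~\ref{thm:curves} follows from a general existence theorem. Let $G$
be a compact group whose irreducible representations satisfy
$\sum_r(\dim r)^{-3}<\infty$. By Weyl's dimension formula, this includes the
connected semisimple Lie groups. Throughout, $\alpha=(r,\chi)$ denotes a pair
consisting of a non-trivial irreducible representation $r$ of $G$ and a
primitive character $\chi$ of conductor $q\ge1$. We put
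$\bar\alpha=(\bar r,\bar\chi)$ and $Q_\alpha=q\dim r$, so that
$\sum_\alpha Q_\alpha^{-3}<\infty$. A family of functions $f_\alpha$ is
\emph{symmetric} if $f_{\bar\alpha}(s)=\overline{f_\alpha(\bar s)}$, and
likewise for constants and measures.

\begin{theorem}[Existence theorem]\label{thm:general}
Fix $G$ as above, a non-trivial self-dual irreducible representation $r_0$,
and numbers $\beta\in(\frac12,1)$ and $M\ge1$. Put
$m_\alpha=\max(7500,M^{-1}\dim r)$. Then there is a number $A_0$ with the
following property. Suppose that we are given:
\begin{itemize}
\item[(H1)] for each prime $p$, a probability measure $\PP_p$ on $G$ such that
$|\int\tr r\,d\PP_p|\le Mp^{-1/4}\dim r$ for all non-trivial irreducible $r$;
\item[(H2)] a set $S$ of primes with $\#\{p\in S:p\le X\}\le M\sqrt X$ for all
$X$, and for each $p\in S$ a symmetric family of Euler factors
$L_p(s,\alpha)=\prod_{i=1}^{\dim r}(1-z_ip^{-s})^{-1}$ with $|z_i|\le1$;
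\item[(H3)] symmetric families of numbers $\epsilon_\alpha$ of modulus $1$ and
of functions $\gamma_\alpha(s)$, each of the form
$c^s\prod_i\Gamma(\lambda_is+\mu_i)$ with $c,\lambda_i>0$ and
$\Re(\mu_i)\ge0$, such that
$$
\Re\frac{\gamma_\alpha'}{\gamma_\alpha}(\tfrac12+it)
\ge m_\alpha\log\bigl(A_0Q_\alpha(1+|t|)\bigr)\quad\text{for all }t\in\R.
$$
\end{itemize}
Then there are elements $\omega_p$ in the support of $\PP_p$, for $p\notin S$,
such that for every $\alpha$,
$$
\Lambda(s,\alpha)=\gamma_\alpha(s)L(s,\alpha),\qquad
L(s,\alpha)=\prod_{p\in S}L_p(s,\alpha)
\prod_{p\notin S}\det\bigl(1-\chi(p)r(\omega_p)p^{-s}\bigr)^{-1},
$$
is entire of finite order, is bounded in vertical strips, and satisfies
$\Lambda(s,\alpha)=\epsilon_\alpha\overline{\Lambda(1-\bar s,\alpha)}$.
Moreover, $L(\beta,\alpha_0)=0$ for $\alpha_0=(r_0,1)$, and the $L(s,\alpha)$
have no other zeros with $\Re(s)\ge\frac{249}{250}$.
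\end{theorem}

The proof of Theorem~\ref{thm:general} has one deep input, the quasi-Riemann
hypothesis. It appears in a recent preprint with an accompanying Lean
formalization, and we use it only in Lemma~\ref{lem:primes}.

\begin{theorem}[{\cite[Theorem~1.1]{openai}}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with $\Re(s)>\frac78$.
\end{theorem}

\subsection{Applications}
Our first application concerns the proposal (3) above.

\begin{corollary}
There are uncountably many tempered balanced analytic $L$-functions of
arithmetic type, in the sense of \cite{fprs}, which share a single functional
equation, have coefficient field $\Q$, and are neither automorphic nor
motivic.
\end{corollary}
\begin{proof}
The functions $L(s,\CC)$ of Theorem~\ref{thm:curves} have conductor $\ell$,
$\Gamma$-factor $\Gamma_\C(s+\frac12)^g$, trivial central character and root
number $\pm1$. They satisfy the local axioms of \cite{fprs} because their Euler
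factors are those of semistable Jacobians, and the global axioms by (ii).
\end{proof}

The second concerns the ring structure in (2). It shows that this structure
does not force the degree to be an integer, even when every Euler factor is
that of an elliptic curve.

\begin{corollary}\label{cor:ring}
Let $d\ge15000$ be real, and put $d_0=1$, $d_1=d$, $d_{k+1}=dd_k-d_{k-1}$.
There are elliptic curves $E_p/\F_p$, with normalized Frobenius classes
$\omega_p\in\SU(2)$, such that for every $k\ge0$ and every primitive $\chi$,
$$
\prod_p\det\bigl(1-\chi(p)\Sym^k(\omega_p)p^{-s}\bigr)^{-1}
$$
is an element of the Selberg class of degree $d_k$. These functions satisfy
Selberg's orthogonality relations. The group generated by their $L$-data is a
ring under the Rankin--Selberg product, and the degree is a ring homomorphism
on it.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:general} with $G=\SU(2)$, $S=\emptyset$, the measures
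of Lemma~\ref{lem:deligne} for $g=1$, and
$$
\epsilon_\alpha=1,\quad
\gamma_\alpha(s)=(A_0Q_\alpha)^{d_ks/2}\Gamma(d_ks/2)
\quad\text{for }\alpha=(\Sym^k,\chi).
$$
Since $d_k/2\ge\max(7500,k+1)$ for $k\ge1$, (H3) follows from Stirling's
formula. As $\log L(s,\alpha)$ is holomorphic for $\Re(s)\ge1$, the
Ingham--Newman Tauberian theorem shows that
$\sum_p\chi(p)\tr\Sym^k(\omega_p)/p$ converges for $k\ge1$. The
Clebsch--Gordan rule now gives the orthogonality relations. Hence the group in
question is isomorphic to the representation ring of
$\SU(2)\times\widehat\Z^\times$, with the tensor product corresponding to the
Rankin--Selberg product. The recurrence for $d_k$ says that the degree is
multiplicative.
\end{proof}

\subsection{Concluding remarks}
\begin{remarks}\hspace{1mm}
\begin{enumerate}
\item
The proof is guided by a count of parameters. In degree $d$, the twisted
functional equations impose roughly $X^{4/d}$ conditions on the coefficients
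up to $X$, which is far fewer than the number of primes when $d$ is large.
Similar counts govern the linear theory of Fourier interpolation
\cite{brs,kns}.
\item
The closest earlier constructions that we know are those of Euler products
with prescribed zeros. These are due to Diamond, Montgomery and Vorhauer
\cite{dmv} over Beurling primes, and to Seip \cite{seip}, Bochkov
\cite{bochkov} and Andersson \cite{andersson} over the rational primes. They
do not produce functional equations. Our random choice of the $\omega_p$, and
the way that we insert the zero at $\beta$, follow this tradition.
\item
Two further ideas are borrowed. We pass the rounding error at each prime on to
larger primes, using a filter with quadratically spaced nodes
(Lemma~\ref{lem:filter}). This is G\"unt\"urk's method \cite{gunturk} for
exponentially accurate one-bit quantization. The construction of entire
functions by rounding an increasing argument (Lemma~\ref{lem:round}) comes
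from work on the Beurling--Malliavin theorem; see \cite{hm}. The new ingredient
joining them is Proposition~\ref{prop:sym}, which restores a functional
equation exactly without disturbing the Euler factors already chosen.
\item
We have not tried to optimize the number $15000$, and it would be interesting
to know the smallest genus in which counterfeits exist. We also do not know
whether there is a counterfeit all of whose $L$-functions satisfy the Riemann
hypothesis.
\end{enumerate}
\end{remarks}

\section{Restoring a functional equation}
Throughout the proofs we write $s=\sigma+it$, and put
$$
\kappa=\tfrac1{250},\qquad a=1-6\kappa,\qquad b=1-\kappa,\qquad
\theta=\tfrac{\kappa}{10}.
$$
Note that $m\ge7500$ implies $30/m\le\kappa$ and $\theta m\ge3$.

In this section we show that a function which is very small at low heights
can be made to satisfy a functional equation by a correction of size
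$O(e^{-x\sigma})$. For a Dirichlet series, such a correction would involve
only the terms $n^{-s}$ with $n\ge e^x$.

\begin{proposition}\label{prop:sym}
Let $m\ge7500$, $x\ge\frac12$ and $|\epsilon|=1$. Let $\q(t)=Q(1+|t|)$, where
$Q$ exceeds a suitable absolute constant. Let $\gamma$ be holomorphic and
non-vanishing on a neighborhood of the half-plane $\sigma\ge\frac12$, of rapid
decay in vertical strips there, and such that
$\Re\frac{\gamma'}{\gamma}(\frac12+it)\ge m\log\q(t)$. Let $D$ be entire and
bounded in vertical strips, with
\begin{equation}\label{eq:Dbound}
|D(a+it)|\le\q(t)^{2\theta m}\cdot
\begin{cases}
\exp(-e^{\kappa x/2})&\text{if }\q(t)^m<e^{15x},\\
1&\text{otherwise.}
\end{cases}
\end{equation}
Then there is an entire function $\Psi$, bounded for $0\le\sigma\le1$, such
that $\Psi(s)=\epsilon\overline{\Psi(1-\bar s)}$ and
\begin{equation}\label{eq:Hbound}
\left|\frac{\Psi(s)}{\gamma(s)}-D(s)\right|
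\le e^{-x(\sigma-a)}\q(t)^{-3\theta m}\quad\text{for }\sigma\ge b.
\end{equation}
\end{proposition}

\subsection{A lemma}
\begin{lemma}\label{lem:round}
Let $\Theta$ be holomorphic and non-vanishing on a neighborhood of
$\sigma\ge\frac12$, with $\Re\frac{\Theta'}{\Theta}(\frac12+it)>0$ for all $t$.
Then there is a holomorphic function $F$ on $\sigma>\frac12$ with $\Re F>0$,
such that $\Xi=\Theta F$ continues to an entire function satisfying
$\Xi(s)=\overline{\Xi(1-\bar s)}$.
\end{lemma}
\begin{proof}
The function $\phi(t)=\Im\log\Theta(\frac12+it)$ is strictly increasing. Let
$\log F$ be a holomorphic function whose imaginary part is the Poisson
integral of $\pi\lfloor\phi/\pi+\frac12\rfloor-\phi$. Then
$|\arg F|<\frac\pi2$, and the boundary values of $\Im\log\Xi$ are given by the
step function $\pi\lfloor\phi/\pi+\frac12\rfloor$.

Between the jumps, $\log\Xi$ continues across the line $\sigma=\frac12$ by
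Schwarz reflection, and $\Xi$ is real on the line. Near a jump $t_0$, the
harmonic function $\Im\log\Xi(s)-\arg(s-\frac12-it_0)$ is bounded and has the
same constant boundary value on both sides of $t_0$. It too continues by
reflection, so $\Xi$ is holomorphic at $\frac12+it_0$, with a simple zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sym}}
Implied constants in this proof are absolute unless we say otherwise. Write
$z=s-\frac12$. For $k\in\Z$ put
$$
y=y_k=x+\frac m8\log\q(k),\qquad T=T_k=\frac2Qe^{2x/m}\q(k)^{1/4},
$$
so that $2y=m\log(QT/2)$, and define
$$
\Theta_k(s)=\gamma(s)(1+z-ik)^{-m}\exp\!\left(-yz-\frac{3yT^2}{T+z}\right).
$$
With $v=t/T$, we have
$$
\Re\frac{\Theta_k'}{\Theta_k}(\tfrac12+it)
\ge m\log\q(t)-m-y+3y\frac{1-v^2}{(1+v^2)^2}.
$$
If $|v|\le\frac12$, the last term is at least $y$. If $|v|\ge\frac12$, it is at
least $-\frac38y$, and $y\le\frac m2\log\q(t)$. In both cases the right-hand
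side is at least $\frac5{16}m\log Q-m>0$. Let $\Xi_k=\Theta_kF_k$ be the entire
function given by Lemma~\ref{lem:round}.

Let $w=a+i\tau$, and let $k$ be the integer nearest to $\tau$. For
$\sigma>\frac12$, the Schwarz--Pick lemma gives
$$
\left|\frac{F_k(s)}{F_k(w)}\right|
\le\frac{|s+\bar w-1|^2}{(\sigma-\frac12)(a-\frac12)}
\ll\frac{|1+z-ik|^2}{\sigma-\frac12}.
$$
We also have $\Re\frac1{T+z}>0$, $|\frac12+w-ik|\le2$ and
$|1+z-ik|\ge\frac13(1+|t-\tau|)$. Therefore
$$
\left|\gamma(w)\frac{\Xi_k(s)}{\Xi_k(w)}\right|
\le e^{O(m)}\frac{|\gamma(s)|}{\sigma-\frac12}\,
\frac{e^{-y(\sigma-a)}}{(1+|t-\tau|)^{m-2}}
\exp\!\left(\frac{3yT^2}{|w-\frac12|}\right).
$$
Using $x\le me^{x/m}$, we see that the last exponent is
$$
\ll\frac{yT^2}{1+|k|}\ll ye^{4x/m}\q(k)^{-1/2}\ll me^{5x/m}\q(\tau)^{-1/3}.
$$
If $\q(\tau)^m\ge e^{15x}$ then this is $O(m)$. Otherwise $m<15x/\log Q$, so the
exponent is $O(xe^{\kappa x/6}/\log Q)$, which is at most $e^{\kappa x/2}$ for
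large $Q$. In either case \eqref{eq:Dbound} yields
\begin{equation}\label{eq:kernel}
\left|\gamma(w)D(w)\frac{\Xi_k(s)}{\Xi_k(w)}\right|
\le e^{O(m)}\frac{|\gamma(s)|}{\sigma-\frac12}\,e^{-x(\sigma-a)}
\frac{\q(k)^{2\theta m-m(\sigma-a)/8}}{(1+|t-\tau|)^{m-2}}
\quad\text{for }\sigma>\tfrac12.
\end{equation}
The left-hand side is unchanged when $s$ is replaced by $1-\bar s$.

Now define, for $\sigma\ne a$,
$$
J(s)=\sum_{k\in\Z}\frac1{2\pi i}\int_{a+i(k-\frac12)}^{a+i(k+\frac12)}
\gamma(w)D(w)\frac{\Xi_k(s)}{\Xi_k(w)}\frac{dw}{w-s}.
$$
The exponent of $\q(k)$ in \eqref{eq:kernel} is less than $m/10$, so the series
converges locally uniformly away from $\sigma=\frac12$. On compact sets near
that line, its finite tails are $o(1)/|\sigma-\frac12|$. The logarithm of the
modulus of a holomorphic function is subharmonic, and $\log|\sigma-\frac12|$ is
locally integrable. Averaging over discs therefore shows that the convergence
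is locally uniform there as well.

Put $I=J$ for $\sigma<a$ and $I=J+\gamma D$ for $\sigma>a$. We claim that $I$ is
entire. Indeed, the function $(\Xi_k(s)/\Xi_k(w)-1)/(w-s)$ is entire in $s$.
Hence, near a point of the line $\sigma=a$, $J$ differs by a holomorphic
function from the Cauchy integral of $\gamma D$ along a segment, and that
integral acquires the term $\gamma D$ when continued from left to right.

By \eqref{eq:kernel} and the decay of $\gamma$, the function
$(\sigma-\frac12)(\sigma-a)I(s)$ is bounded for $-1\le\sigma\le2$, with a bound
depending on all of the data. Averaging $\log|I|$ over discs once more, we see
that $I$ is bounded for $0\le\sigma\le1$.

Set $\Psi(s)=I(s)+\epsilon\overline{I(1-\bar s)}$. This satisfies the functional
equation, and for $\sigma\ge b$ we have
$\Psi(s)-\gamma(s)D(s)=J(s)+\epsilon\overline{J(1-\bar s)}$. Since
$2\theta-(b-a)/8\le-4\theta$ and $\q(t)\le\q(\tau)(1+|t-\tau|)$, it follows from
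\eqref{eq:kernel} that
$$
\left|\frac{\Psi(s)}{\gamma(s)}-D(s)\right|
\le e^{O(m)}e^{-x(\sigma-a)}\int_\R
\frac{\q(\tau)^{-4\theta m}\,d\tau}{(1+|t-\tau|)^{m-2}}
\le e^{O(m)}e^{-x(\sigma-a)}\q(t)^{-4\theta m}.
$$
For large $Q$, this implies \eqref{eq:Hbound}.

\section{Proof of Theorem~\ref{thm:general}}
In this section, implied constants depend at most on $G$, $r_0$, $\beta$ and
$M$, unless indicated by subscripts. We write
$\Lg_\alpha(t)=\log(3Q_\alpha(1+|t|))$. For a measure $\varepsilon$ on $\R$ we put
$\widehat\varepsilon(s)=\int e^{-sx}\,d\varepsilon(x)$, and we identify a
function $f$ with the measure $f(x)\,dx$.

\subsection{Lemmas}
\begin{lemma}\label{lem:primes}
Let $\xi$ be a character modulo $q$, and let $\delta=1$ if $\xi$ is principal
and $\delta=0$ otherwise. For $Y\ge1$ and $t\in\R$,
$$
\sum_{p\le Y}\xi(p)p^{-it}\log p=\delta\int_1^Yv^{-it}\,dv
+O\Bigl(Y^{1-12\kappa}\sqrt{\log(3q(1+|t|))}\Bigr).
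$$
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:qrh} and the partial fraction expansion of the logarithmic
derivative,
$$
\frac{L'}{L}(w,\xi)+\frac{\delta}{w-1}\ll\log(3q(1+|\Im(w)|))
\quad\text{for }\Re(w)\ge\tfrac89.
$$
Apply Perron's formula to $-\frac{L'}{L}(w+it,\xi)$, truncated at a height in
$[Y,3Y]$ that differs from $|t|$ by at least $Y/2$, and shift the contour to
$\Re(w)=\frac89$. If the pole is not crossed then the main term is $O(1)$. Thus
we obtain the stated formula with error $O(Y^{9/10}\log(3q(1+|t|)))$. The error
is also trivially $O(Y)$. We take the geometric mean of these bounds, noting
that $\frac{19}{20}<1-12\kappa$.
\end{proof}

The next lemma shows that the primes in a short interval can imitate any
sufficiently small family of densities, for all $\alpha$ at once.

\begin{lemma}\label{lem:block}
Let $I=[x,x+h)$ with $x\ge\frac12\ge h>0$, and put $X=e^x$ and
$\|c\|=\sup_I|c|+h\sup_I|c'|$. Let $c_\alpha$ be a symmetric family of $C^1$
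functions on $I$ with
\begin{equation}\label{eq:small}
\sum_\alpha Q_\alpha\|c_\alpha\|\le\frac{X}{4x}.
\end{equation}
Then there are elements $\omega_p$ in the support of $\PP_p$, for $\log p\in I$,
such that for all $\alpha$ and $t$,
$$
\sum_{\log p\in I}\chi(p)\tr r(\omega_p)p^{-it}=\int_Ic_\alpha(y)e^{-ity}\,dy
+O\Bigl(X^{1-12\kappa}\sqrt{\Lg_\alpha(t)}\dim r\Bigr).
$$
\end{lemma}
\begin{proof}
For $\log p\in I$, consider the function on $G$ given by
$$
w_p=1+\frac{\log p}{p}\sum_\alpha c_\alpha(\log p)\,\overline{\chi(p)\tr r}.
$$
It is real by symmetry, and $|w_p-1|\le\frac12$ by \eqref{eq:small}. Choose the
$\omega_p$ independently, with laws proportional to $w_p\,d\PP_p$.

Decomposing $r\otimes\overline{r'}$ into irreducibles, we see from (H1) that
$\int\tr r\,\overline{\tr r'}\,d\PP_p=\delta_{rr'}+O(p^{-1/4}\dim r\dim r')$.
Hence $\int w_p\,d\PP_p=1+O(p^{-1/4})$ and
$$
\mathbb{E}\tr r(\omega_p)=\frac{\log p}{p}\sum_\psi c_{(r,\psi)}(\log p)
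\overline{\psi(p)}+O(p^{-1/4}\dim r),
$$
where $\psi$ runs over the primitive characters. Multiply by $\chi(p)p^{-it}$ and
sum over $p$, using partial summation and Lemma~\ref{lem:primes} with
$\xi=\chi\bar\psi$. Only $\psi=\chi$ gives a main term, namely
$\int_Ic_\alpha(y)e^{-ity}\,dy$. Each $\psi$ gives an error
$O(X^{-12\kappa}Q_{(r,\psi)}\|c_{(r,\psi)}\|\sqrt{\Lg_\alpha(t)})$. By
\eqref{eq:small}, the formula of the lemma therefore holds for the expected
value of its left-hand side.

Let $Z_\alpha(t)$ be the deviation from the expected value. There are at most
$2X$ terms, so for any $B>0$, Hoeffding's inequality gives
$$
\operatorname{Prob}\Bigl(|Z_\alpha(t)|>BX^{3/4}\sqrt{\Lg_\alpha(t)}\dim r\Bigr)
\le4\bigl(3Q_\alpha(1+|t|)\bigr)^{-B^2\sqrt X/8}.
$$
If $B$ is large in terms of $G$, the sum of these bounds over all $\alpha$ and
all $t\in X^{-1}\Z$ is less than $1$. We fix an outcome avoiding all of these
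events. Since $Z_\alpha'(t)\ll xX\dim r$, the estimate extends to every $t\in\R$.
\end{proof}

\begin{lemma}\label{lem:filter}
Let $K$ be a positive integer and $0<h\le1/(6K^2)$. There is a smooth real
function $f$, supported in $[h,1]$, such that $\int|f|\le2K$,
$\widehat f(it)\ll K(1+h|t|)^{-3}$, and
$$
|1-\widehat f(s)|\le e^{-K}\quad\text{for }\sigma\ge0,\ |s|\le K.
$$
\end{lemma}
\begin{proof}
Fix $v\in[h,2h]$. Lagrange interpolation at the nodes $n^2v$, $1\le n\le K$,
evaluated at $0$, has coefficients
$$
b_n=\prod_{l\ne n}\frac{l^2}{l^2-n^2}
=\frac{2(-1)^{n-1}K!^2}{(K-n)!\,(K+n)!}\in[-2,2].
$$
The $K$th derivative of $y\mapsto e^{-sy}$ is bounded by $|s|^K$ for $y\ge0$, so
the remainder formula gives
$$
\biggl|1-\sum_{n=1}^Kb_ne^{-sn^2v}\biggr|
\le\frac{|s|^K}{K!}\prod_{n=1}^Kn^2v\le(2K^2h)^K\le e^{-K}.
$$
Now average over $v$. That is, fix a smooth probability density $\varphi$
supported in $[1,2]$, and put $f(y)=\sum_nb_n(n^2h)^{-1}\varphi(y/n^2h)$.
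\end{proof}

\subsection{The zero at $\beta$}
Fix a smooth function $\eta$ that equals $0$ on $(-\infty,0]$ and $1$ on
$[1,\infty)$, and a large number $x_*$. For $\alpha=\alpha_0$ put
$$
\rho(x)=-\eta(x-x_*)\frac{e^{\beta x}}{x},\qquad B(s)=e^{\widehat\rho(s)},\qquad
R(s)=(s-\beta)(s-1+\beta).
$$
For every other $\alpha$ put $\rho=0$ and $B=R=1$. In the first case, integration
by parts gives
$$
\frac{B'}{B}(s)=\frac1{s-\beta}\int_\R\eta'(x-x_*)e^{(\beta-s)x}\,dx.
$$
Thus $B$ is entire and bounded in vertical strips, and its only zero is a simple
one at $\beta$. Hence $\tilde\gamma_\alpha=\gamma_\alpha B/R$ is holomorphic and
non-vanishing for $\sigma>1-\beta$, with rapid decay in vertical strips.

Let $A$ be a large number, to be chosen after $x_*$, and put
$\q_\alpha(t)=AQ_\alpha(1+|t|)$. The logarithmic derivative of $B/R$ is bounded on
$\sigma=\frac12$. So if $A_0$ is large in terms of $A$ and $x_*$, then (H3) implies
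that $\tilde\gamma_\alpha$ satisfies the hypotheses of
Proposition~\ref{prop:sym}, with $m=m_\alpha$ and $\q=\q_\alpha$. From now on we
usually omit the subscript $\alpha$.

\subsection{The construction}
Define
$$
x_0=\tfrac12,\quad X_j=e^{x_j},\quad h_j=\tfrac12X_j^{-3\kappa},\quad
x_{j+1}=x_j+h_j,\quad I_j=[x_j,x_{j+1}),\quad K_j=\lceil X_j^\kappa\rceil.
$$
Then $x_j\to\infty$ and $x_{j+1}\le x_j+x_0\le2x_j$. Comparison with an integral
gives $\sum_jX_j^{-4\kappa}\ll1$.

We say that $\alpha$ is \emph{active} at step $j$ if
$(AQ_\alpha)^{m_\alpha}<e^{15x_{j+1}}$. In that case
\begin{equation}\label{eq:active}
AQ_\alpha<X_j^\kappa\quad\text{and}\quad\dim r\ll x_j,
\end{equation}
so for large $A$ we may apply Lemma~\ref{lem:filter} with $K_j$ and $h_j$. Let
$f_j$ be the resulting function. If $\alpha$ is not active, put $f_j=0$.

At step $j$ we will define a symmetric family of functions $c_j$ on $I_j$
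satisfying \eqref{eq:small}, and choose the $\omega_p$ with $\log p\in I_j$ by
Lemma~\ref{lem:block}, discarding those with $p\in S$. This determines the terms
$n^{-s}$ of $\log L(s,\alpha)$ with $\log n\in I_j$. Write their sum as
$\widehat\varpi_j(s)$, where $\varpi_j$ is an atomic measure on $I_j$, and define
the \emph{rounding error}
$$
\varepsilon_j=\varpi_j-c_j\mathbf{1}_{I_j}.
$$
It is symmetric and has total variation $O(X_j\dim r)$. The higher prime powers
and the primes in $S$ contribute $O(\sqrt{X_j}\dim r)$, so Lemma~\ref{lem:block}
gives
\begin{equation}\label{eq:eps}
\widehat\varepsilon_j(it)\ll X_j^{1-12\kappa}\sqrt{\Lg(t)}\dim r.
\end{equation}
The implied constants here do not depend on $j$ or $A$. In particular, they do
not grow in the course of the induction.

Suppose that the steps $i<j$ have been carried out. We show how to define $c_j$.

\subsubsection*{The accumulated error}
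The function $X_i^s\widehat\varepsilon_i(s)$ is bounded for $\sigma\ge0$. By
Poisson's formula it obeys the bound \eqref{eq:eps}, with $i$ in place of $j$,
throughout $0\le\sigma\le2$. Using the total variation for $\sigma\ge2$, we get
$\widehat\varepsilon_i(s)\ll X_i^{-6\kappa}\sqrt{\Lg(t)}\dim r$ for all
$\sigma\ge a$. Now $\dim r\le Mm$ and $\log\q(t)\ge2\sqrt{\Lg(t)\log(A/3)}$. Hence,
for large $A$,
\begin{equation}\label{eq:ubound}
\sum_{i<j}(1+2K_i)|\widehat\varepsilon_i(s)|\le\theta m\log\q(t)
\quad\text{for }\sigma\ge a.
\end{equation}
For $i<j$ and $l\le j$ put
$$
e_i=(1-\widehat f_i)\,\widehat\varepsilon_i,\qquad
E_l=\exp\Bigl(\sum_{0\le i<l}e_i\Bigr),\qquad D_i=E_{i+1}-E_i,
$$
and set $D_{-1}=E_0=1$. These functions are entire and bounded in vertical
strips. For $\sigma\ge a$, \eqref{eq:ubound} gives $|E_l|^{\pm1}\le\q^{\theta m}$ and
$$
|D_i|\le|e_i|\q^{\theta m}\le\q^{2\theta m}.
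$$

We claim that $D_i$ satisfies \eqref{eq:Dbound} with $x=x_{i+1}$. Suppose that
$\q(t)^m<e^{15x_{i+1}}$. Then $i\ne-1$, $\alpha$ is active at step $i$, and
$1+|t|\le\q(t)<X_i^\kappa\le K_i$. By Lemma~\ref{lem:filter}, at the point of
height $t$ on the line $\sigma=a$ we have
$|e_i|\le e^{-K_i}|\widehat\varepsilon_i|$. Since $K_i\ge e^{\kappa x_{i+1}/2}$,
the claim follows.

\subsubsection*{The correction}
Let $\Psi_i$ be the function that Proposition~\ref{prop:sym} attaches to $D_i$
and $x_{i+1}$, chosen once and for all. Replacing $\Psi_{i,\alpha}(s)$ by its
average with $\overline{\Psi_{i,\bar\alpha}(\bar s)}$, we may assume that it is
symmetric. Put
$$
\Phi_l=\sum_{-1\le i<l}\Psi_i,\qquad H_l=\frac{\Phi_l}{\tilde\gamma}-E_l.
$$
As $b-a=5\kappa$, summing \eqref{eq:Hbound} gives $H_l\ll\q^{-3\theta m}$ for
$\sigma\ge b$. For large $A$ we thus have $|H_l/E_l|\le\frac12$, and we may define
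\begin{equation}\label{eq:W}
W_l=\log\Bigl(1+\frac{H_l}{E_l}\Bigr)\ll\q^{-2\theta m}\le\q^{-6}
\quad\text{for }\sigma\ge b.
\end{equation}
Then $\Phi_l=\tilde\gamma E_le^{W_l}$. Let
$$
\nu_l(x)=\frac1{2\pi i}\int_{\Re(s)=\sigma}W_l(s)e^{sx}\,ds.
$$
This is a $C^1$ function of $x$, independent of the choice of $\sigma\ge b$.

The essential point is that later corrections leave earlier ones alone:
\begin{equation}\label{eq:causal}
\nu_0=0\text{ on }(-\infty,x_0],\qquad
\nu_{i+1}=\nu_i\text{ on }(-\infty,x_{i+1}].
\end{equation}
To see this, note that for $\sigma\ge b$ we have
$e_i\ll_{i,\alpha}e^{-x_i\sigma}$, while \eqref{eq:Hbound} gives
$H_i\ll_ie^{-x_0\sigma}\q^{-3\theta m}$ and
$H_{i+1}-H_i\ll_ie^{-x_{i+1}\sigma}\q^{-3\theta m}$. As $x_0+x_i\ge x_{i+1}$,
$$
W_{i+1}-W_i\ll\frac{|H_{i+1}-H_i|}{|E_{i+1}|}
+|H_i|\left|\frac1{E_{i+1}}-\frac1{E_i}\right|
\ll_{i,\alpha}e^{-x_{i+1}\sigma}\q^{-6}.
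$$
Similarly $W_0\ll e^{-x_0\sigma}\q^{-6}$. Letting $\sigma\to\infty$ in the
definition of $\nu_l$ proves \eqref{eq:causal}.

\subsubsection*{The next block}
We now define, on $I_j$,
\begin{equation}\label{eq:c}
c_j=\rho+\nu_j-\sum_{0\le i<j}f_i*\varepsilon_i.
\end{equation}
This is symmetric. To verify \eqref{eq:small}, we show that each of the three
terms contributes at most $X_j/(12x_j)$.

The first contributes $O(X_j^\beta)$, and nothing unless $x_j\ge x_*-\frac12$.
This is acceptable if $x_*$ is large. By \eqref{eq:W}, the second contributes
$\ll X_j^b\sum_\alpha Q_\alpha(AQ_\alpha)^{-6}\ll A^{-6}X_j^b$, which is
acceptable if $A$ is large.

For the third, note that $f_i*\varepsilon_i$ is supported in $[x_{i+1},x_i+2]$.
Only $O(X_j^{3\kappa})$ values of $i$ contribute, and for these $X_i\asymp X_j$ and
$h_j\le h_i$. If $\alpha$ is active at step $i$, then Fourier inversion,
\eqref{eq:eps} and Lemma~\ref{lem:filter} give
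$$
\|f_i*\varepsilon_i\|\ll K_iX_i^{1-12\kappa}\dim r
\int_\R\frac{\sqrt{\Lg(t)}\,dt}{(1+h_i|t|)^2}\ll x_i^2X_i^{1-8\kappa}.
$$
By \eqref{eq:active}, the active $\alpha$ have $Q_\alpha\le X_i^\kappa$, and they
involve at most $X_i^{2\kappa}$ characters and $O(x_i^3)$ representations. The
total contribution is therefore $O(x_j^5X_j^{1-2\kappa})$. It vanishes unless
$X_j^\kappa>A$, so it is acceptable if $A$ is large.

None of the conditions imposed on $x_*$ and $A$ depends on $j$, so the
construction continues indefinitely.

\subsection{Passage to the limit}
By \eqref{eq:ubound} and \eqref{eq:Hbound}, the sequences $E_j$ and $W_j$ converge
locally uniformly for $\sigma\ge b$, say to $E$ and $W$. Each $\Phi_j$ is entire,
is bounded for $0\le\sigma\le1$, and satisfies
$\Phi_j(s)=\epsilon\overline{\Phi_j(1-\bar s)}$. Moreover,
\begin{equation}\label{eq:Phibound}
|\Phi_j|\le2|\tilde\gamma|\q^{\theta m}\quad\text{for }\sigma\ge b.
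\end{equation}
By the Phragm\'en--Lindel\"of principle, the $\Phi_j$ are uniformly bounded for
$1-b\le\sigma\le b$. By Vitali's theorem they converge to an entire function
$\Phi$. It satisfies the same functional equation and bounds, and
$\Phi=\tilde\gamma Ee^W$ for $\sigma\ge b$.

By \eqref{eq:W} and dominated convergence, $\nu_j$ converges to the inverse
transform $\nu$ of $W$. By \eqref{eq:causal}, $\nu$ vanishes on $(-\infty,x_0]$ and
equals $\nu_j$ on $I_j$. As $\nu(x)\ll e^{bx}$, we have $\widehat\nu=W$ for
$\sigma>b$. Further, $f_i*\varepsilon_i$ vanishes on $I_j$ when $i\ge j$. Summing
\eqref{eq:c} over $j$, we therefore get
$$
\sum_j\varpi_j=\rho+\nu+\sum_j(\varepsilon_j-f_j*\varepsilon_j).
$$
For $\sigma>2$ the transforms of all terms converge absolutely, and we obtain
$L(s,\alpha)=B(s)E(s)e^{W(s)}$. In other words,
$$
\Lambda(s,\alpha)=R(s)\Phi(s).
$$

Since $R(s)=\overline{R(1-\bar s)}$, this gives the continuation and the
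functional equation. The growth conditions follow from \eqref{eq:Phibound},
Stirling's formula and the Phragm\'en--Lindel\"of principle. Finally, $\Phi$ does
not vanish for $\sigma\ge b$, and $R(\beta)=0$ when $\alpha=\alpha_0$. This proves
Theorem~\ref{thm:general}.

\section{Proof of Theorem~\ref{thm:curves}}
In this section $G=\USp(2g)$, $r_0$ is the standard representation, and implied
constants may depend on $g$ and $\lambda_0$.

\subsection{The measures}
For a prime $p$, let $n_p$ be the largest factorial such that
$\#\GL_{2g}(\Z/n_p\Z)\le p^{1/4}$. Then $p\nmid n_p$, and any given integer divides
$n_p$ for all large $p$.

\begin{lemma}\label{lem:deligne}
Let $g\ge1$. There are probability measures $\PP_p$ on $G$, satisfying (H1) for
some $M$, such that each point in the support of $\PP_p$ represents the normalized
Frobenius class of a curve of genus $g$ over $\F_p$. For large $p$, the Jacobian of
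that curve has the same $n_p$-torsion as the Jacobian of $C$ modulo $p$.
\end{lemma}
\begin{proof}
For finitely many $p$ we may take the point mass attached to any curve, so assume
that $p$ is large. Consider the family $y^2=(x^{2g}-1)(x-\lambda)$ over
$U=\{\lambda\in\A^1_{\F_p}:\lambda^{2g}\ne1\}$, with Jacobians $J_\lambda$. Its first
cohomology, normalized to have weight $0$, is a lisse sheaf $\mathcal F$ on $U$. It
is tamely ramified and has geometric monodromy group $\Sp(2g)$; see
\cite[\S10.1, in particular Theorem~10.1.16]{ks}.

The isomorphisms $J_{\lambda_0}[n_p]\to J_\lambda[n_p]$ form a finite \'etale cover of
$U$. Let $V$ be its connected component through the identity over $\lambda_0$. It is
geometrically connected, since it has a rational point. Geometrically it is a Galois
cover of degree $e\le p^{1/4}$, so it is tame. As $\Sp(2g)$ is connected, it is still
the geometric monodromy group of $\mathcal F$ on $V$.

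For irreducible $r$, the sheaf $r(\mathcal F)$ on $V$ thus has Euler characteristic
$e(1-2g)\dim r$, and it has no $H^2_c$ unless $r$ is trivial. By the trace formula
and Deligne's theorem \cite{deligne},
$$
\biggl|\sum_{v\in V(\F_p)}\tr r(\mathrm{Frob}_v)-\delta_{r,1}\,p\biggr|
\le2ge\sqrt p\dim r\le2gp^{3/4}\dim r.
$$
We take $\PP_p$ to be the distribution of (a representative of) $\mathrm{Frob}_v$,
for $v$ uniformly distributed in $V(\F_p)$.
\end{proof}

\subsection{The local data at $\infty$ and $\ell$}
Let $C_\infty=C$. For $\ell\nmid2g$, let $C_\ell$ be the curve
$y^2=(x^{2g}-1)(x-1-\ell)$. Its reduction is irreducible with a single node. Hence
$\phi_\ell$ is trivial on inertia and has a monodromy operator $\mathsf n$ of rank
$1$, so its conductor is $\ell$.

For $p\ne\ell$, the conductor and root number of $(r\circ\phi_p)\otimes\chi_p$ do not
depend on the unramified parameter $\phi_p$, because $\det r=1$. Thus the quantities
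$N$, $\epsilon_\alpha$ and $\gamma_\alpha(s)=N^{s/2}L(s,V_\infty)$ of
Definition~\ref{def:adelic} are already determined, as is $L_\ell(s,\alpha)$. These
families are symmetric; for the root numbers, this follows from
$\epsilon_\alpha\epsilon_{\bar\alpha}=\prod_v\chi_v(-1)^{\dim r}=1$. By temperedness,
$L_\ell(s,\alpha)$ has the form required in (H2).

It remains to check the inequality in (H3). Write $d=\dim r$, so that
$d\ge2g\ge30000$.

The conjugates of $\mathsf n$ span the simple Lie algebra $\mathfrak{sp}_{2g}(\C)$.
Some $\dim G$ of them therefore have no common kernel in $r$, so $\mathsf n$ has rank
at least $d/\dim G$ in $r$. The exponent of $\ell$ in $N$ is this rank if
$\ell\nmid q$, and is $d\operatorname{ord}_\ell(q)$ otherwise. Hence
$N\ge\max(q^d,\ell^{d/\dim G})$.

Next, let $k_1,\ldots,k_d$ be the eigenvalues in $r$ of the Lie algebra element
$\operatorname{diag}(1_g,-1_g)$. Then
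$L(s,V_\infty)=\prod_{i=1}^d\Gamma_\R(s+\mu_i)$ with real $\mu_i\ge|k_i|/2$. If $w$ is
the highest weight of $r$, then $k_i\ll|w|$. On the other hand, the trace form of $r$
is $d/\dim G$ times the Casimir eigenvalue times the Killing form, so
$\sum_ik_i^2\gg d|w|^2$. As $k^{-2}\log(1+k)$ is decreasing, we get
$$
\sum_{i=1}^d\log(1+|k_i|)\gg d\log(1+|w|)\gg d\log d,
$$
where the last step uses Weyl's dimension formula.

By Stirling's formula, there is thus a number $c=c(g)>0$ such that
\begin{align*}
\Re\frac{\gamma_\alpha'}{\gamma_\alpha}(\tfrac12+it)
&=\frac12\log N+\frac12\sum_{i=1}^d\log(1+\mu_i+|t|)+O(d)\\
&\ge\frac d4\log\bigl(q(1+|t|)\bigr)+cd\log(\ell d)-O(d).
\end{align*}
Enlarge the constant $M$ of Lemma~\ref{lem:deligne} so that $M\ge\max(4,1/c)$. Then
$m_\alpha\le d/4$ and $m_\alpha\log d\le cd\log d+O(d)$. Since $A_0$ does not depend
on $\ell$, (H3) holds for all sufficiently large $\ell$.

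\subsection{Conclusion}
By (H1), the measures $\PP_p$ converge to Haar measure on conjugacy classes. So for
large $p$, the support of $\PP_p$ contains two elements with different characteristic
polynomials. Let $S'$ be an infinite set of such primes, not containing $\ell$, and
so sparse that $S=S'\cup\{\ell\}$ satisfies (H2).

For each $p\in S'$, choose one of the two elements as $\omega_p$, and use it to define
$L_p(s,\alpha)$. Theorem~\ref{thm:general} supplies the remaining $\omega_p$. For
$p\ne\ell$, let $C_p$ be the generic fiber of a lift to $\Z_p$ of a curve
corresponding to $\omega_p$ in Lemma~\ref{lem:deligne}. The resulting adelic curve
satisfies (i)--(iv); for trivial $r$, (iv) is part of Theorem~\ref{thm:qrh}.

Varying the choices on $S'$ gives a continuum of distinct $L$-functions. Only
countably many of them can agree at almost all primes with any one Euler product.
There are countably many motives over $\Q$, so to prove (v) it is enough to show that
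only countably many automorphic products can occur.

Suppose then that $L(s,\CC)$ agrees at almost all primes with
$\prod_iL(s,\pi_i)^{n_i}$, where the $\pi_i$ are distinct unitary cuspidal
representations and the $n_i$ are non-zero integers. Then $L(s,\CC,r_0\otimes r_0)$
agrees at almost all primes with
$\prod_{i,j}L(s,\pi_i\times\widetilde\pi_j)^{n_in_j}$. The former has a simple pole at
$s=1$, by (ii). By \cite{js,shahidi}, the partial $L$-function of
$\pi_i\times\widetilde\pi_j$ has a simple pole at $s=1$ if $i=j$, and is finite and
non-zero there otherwise. Hence $\sum_in_i^2=1$.

Comparing Euler factors, we find that the product is $L(s,\pi)$ for a single cuspidal
representation $\pi$ of $\GL_{2g}(\A_\Q)$ with trivial central character. There are
only countably many such $\pi$. Discarding a countable set of our adelic curves, we
obtain (v).

\begin{thebibliography}{99}
\bibitem{andersson} J.~Andersson, \emph{Mittag-Leffler type theorems for Helson
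zeta-functions}, arXiv:2408.15713.
\bibitem{bochkov} I.~Bochkov, \emph{Helson zeta functions for characters with finitely
many values}, arXiv:2207.08659.
\bibitem{brs} A.~Bondarenko, D.~Radchenko, and K.~Seip, \emph{Fourier interpolation
with zeros of zeta and $L$-functions}, Constr. Approx. \textbf{57} (2023), 405--461.
\bibitem{booker} A.~R. Booker, \emph{$L$-functions as distributions}, Math. Ann.
\textbf{363} (2015), 423--454.
\bibitem{blz} A.~R. Booker, M.~Lee, and N.~Zubrilina, \emph{Towards a twistless
converse theorem}, arXiv:2611.07921.
\bibitem{cps} J.~W. Cogdell and I.~I. Piatetski-Shapiro, \emph{Converse theorems for
$\mathrm{GL}_n$}, Publ. Math. IH\'ES \textbf{79} (1994), 157--214.
\bibitem{cg} J.~B. Conrey and A.~Ghosh, \emph{On the Selberg class of Dirichlet
series: small degrees}, Duke Math. J. \textbf{72} (1993), 673--693.
\bibitem{deligne} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES
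\textbf{52} (1980), 137--252.
\bibitem{dmv} H.~G. Diamond, H.~L. Montgomery, and U.~M.~A. Vorhauer, \emph{Beurling
primes with large oscillation}, Math. Ann. \textbf{334} (2006), 1--36.
\bibitem{fprs} D.~W. Farmer, A.~Pitale, N.~C. Ryan, and R.~Schmidt, \emph{Analytic
$L$-functions: definitions, theorems, and connections}, Bull. Amer. Math. Soc.
\textbf{56} (2019), 261--280.
\bibitem{gunturk} C.~S. G\"unt\"urk, \emph{One-bit sigma-delta quantization with
exponential accuracy}, Comm. Pure Appl. Math. \textbf{56} (2003), 1608--1630.
\bibitem{hm} V.~Havin and J.~Mashreghi, \emph{Admissible majorants for model subspaces
of $H^2$. I, II}, Canad. J. Math. \textbf{55} (2003), 1231--1301.
\bibitem{js} H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the
classification of automorphic forms. II}, Amer. J. Math. \textbf{103} (1981), 777--815.
\bibitem{kmpsw} J.~Kaczorowski, G.~Molteni, A.~Perelli, J.~Steuding, and J.~Wolfart,
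\emph{Hecke's theory and the Selberg class}, Funct. Approx. Comment. Math. \textbf{35}
(2006), 183--193.
\bibitem{kp1} J.~Kaczorowski and A.~Perelli, \emph{On the structure of the Selberg
class, I: $0\le d\le1$}, Acta Math. \textbf{182} (1999), 207--241.
\bibitem{kp7} \bysame, \emph{On the structure of the Selberg class, VII: $1<d<2$},
Ann. of Math. \textbf{173} (2011), 1397--1441.
\bibitem{kp22} \bysame, \emph{Classification of $L$-functions of degree $2$ and
conductor $1$}, Adv. Math. \textbf{408} (2022), 108569.
\bibitem{ks} N.~M. Katz and P.~Sarnak, \emph{Random matrices, Frobenius eigenvalues,
and monodromy}, Amer. Math. Soc. Colloq. Publ., vol.~45, 1999.
\bibitem{kns} A.~Kulikov, F.~Nazarov, and M.~Sodin, \emph{Fourier uniqueness and
non-uniqueness pairs}, arXiv:2306.14013.
\bibitem{oliver} T.~Oliver, \emph{Classification of low degree $L$-data},
arXiv:2612.26399.
\bibitem{openai} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane
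$\Re s>7/8$}, preprint, 30 September 2026, \url{github.com/openai/math}.
\bibitem{seip} K.~Seip, \emph{Universality and distribution of zeros and poles of some
zeta functions}, J. Anal. Math. \textbf{141} (2020), 331--381.
\bibitem{selberg} A.~Selberg, \emph{Old and new conjectures and results about a class
of Dirichlet series}, Proceedings of the Amalfi Conference on Analytic Number Theory,
Univ. Salerno, 1992, pp.~367--385.
\bibitem{serre} J.-P. Serre, \emph{Facteurs locaux des fonctions z\^eta des
vari\'et\'es alg\'ebriques (d\'efinitions et conjectures)}, S\'eminaire
Delange--Pisot--Poitou (1969/70), exp.~19.
\bibitem{shahidi} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math.
\textbf{103} (1981), 297--355.
\bibitem{tate} J.~Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math.,
vol.~33, part~2, 1979, pp.~3--26.
\bibitem{weil} A.~Weil, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch
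Funktionalgleichungen}, Math. Ann. \textbf{168} (1967), 149--156.
\end{thebibliography}
\end{document}
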